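\documentclass[11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Gram}{\operatorname{Gram}}
\newcommand{\one}{\mathbf 1}

\title{\bf Uniform rectifiability of collapsed manifolds\\ with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

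\begin{document}
\maketitle

\begin{abstract}
We prove that a typical point of a manifold with Ricci curvature bounded below has only boundedly many dyadic scales at which the manifold fails to look Euclidean. The bound has an exponential tail and requires no lower bound on the volume. It follows that all but an $\eps$-fraction of any unit ball embeds in a Euclidean space of dimension $O(\log(1/\eps))$ with distortion $O(\sqrt{\log(1/\eps)})$, where the constants depend only on the dimension of the manifold. In place of the Bishop--Gromov volume ratio we use the Fisher information of the heat kernel, whose total variation across scales stays bounded under collapse.
\end{abstract}

\section{Introduction}

Limits of manifolds with Ricci curvature bounded below are rectifiable, and have Euclidean tangent cones almost everywhere \cite{CC96,CC97,CC00}. When the volume of unit balls is bounded below, these statements have quantitative versions that hold uniformly on the manifolds themselves \cite{CN13,HVV}. In this note we remove the volume assumption: we show that collapsed manifolds are also Euclidean at most locations and scales, and that most of every ball admits a bi-Lipschitz chart, with constants that do not see the collapse.

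\medskip

We first fix our terminology. Throughout, $(M,g)$ is a complete connected Riemannian manifold of dimension $n\geq2$, without boundary, with distance $d$. For $0\leq k\leq n$, we call a ball $B(x,r)$ \textbf{$(k,\eps)$-Euclidean} if its closure, pointed at $x$, is within pointed Gromov--Hausdorff distance $\eps r$ of the closed ball of radius $r$ about the origin of $\R^k$. (The space $\R^0$ is a point.) We call it \textbf{$\eps$-Euclidean} if this holds for some $k$, and define
\[
N_\eps(x):=\#\bigl\{j\geq0: B(x,2^{-j})\text{ is not $\eps$-Euclidean}\bigr\}.
\]
The dimension $k$ is allowed to depend on both the point and the scale, as it must when $M$ is collapsed.

\begin{theorem}\label{thm:main}
For each $n\geq 2$ and $\eps>0$ there exist positive constants $c=c(n,\eps)$ and $C=C(n,\eps)$ such that the following holds. If $\Ric\geq-(n-1)$, then
\[
\vol\bigl\{x\in B(p,1):N_\eps(x)\geq m\bigr\}\leq Ce^{-cm}\vol B(p,1)
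\]
for every $p\in M$ and $m\geq0$.
\end{theorem}

Informally, as we zoom in on a typical point we see a Euclidean space at all but a bounded number of scales, however thin the manifold is and however widely the exceptional scales are spaced. After rescaling, the theorem applies inside every ball of radius at most $1$, and inside every ball if $\Ric\geq0$. The non-Euclidean balls therefore satisfy a Carleson packing condition. In the language of David and Semmes \cite{DS}, this is a \emph{bilateral weak geometric lemma}, here for measures that are not uniformly Ahlfors regular. Our second result is the corresponding statement about charts.

\begin{theorem}\label{thm:embed}
For each $n\geq2$ there exists $C=C(n)$ such that the following holds. If $\Ric\geq-(n-1)$, $p\in M$ and $0<\eps\leq1/2$, then there exist a compact set $E\subseteq\overline B(p,1)$ with $\vol E\geq(1-\eps)\vol B(p,1)$, an integer $q\leq C\log(1/\eps)$, and a $C\sqrt{\log(1/\eps)}$-Lipschitz map $F:M\to\R^q$ such that
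\[
|F(x)-F(y)|\geq d(x,y)\qquad\text{for all }x,y\in E.
\]
\end{theorem}

\begin{remark}
These theorems answer the question of whether the quantitative theory of \cite{HVV} survives collapse. We do not know of a place where this question has been stated as a formal conjecture. We do not determine whether the \emph{whole} ball embeds with distortion $C(n)$, and we do not treat general $\mathrm{RCD}$ spaces. The constants $c$ and $C$ come from compactness arguments and are not explicit.
\end{remark}

\begin{example}
The following examples show what can and cannot be expected. Let $M$ be a nonnegatively curved surface that agrees with a flat cone of angle $\pi$ outside a ball of radius $\rho\ll1$ about its tip, and let $\eps$ be small. A point at distance about $2^{-m}\geq\rho$ from the tip has $N_\eps\geq m-O(1)$, and such points fill a proportion of order $4^{-m}$ of the unit ball about the tip. Thus $N_\eps$ has no pointwise bound, and the exponential tail in Theorem~\ref{thm:main} is optimal. Next let $M$ be a flat cylinder of circumference $\rho\ll1$. The ratio $r^{-2}\vol B(x,r)$ halves at each of the roughly $\log_2(1/\rho)$ scales between $\rho$ and $1$, although almost all of these scales are Euclidean with $k=1$. So the volume ratio cannot count the bad scales. Finally, volume doubling and a Poincar\'e inequality are not enough for Theorem~\ref{thm:embed}: the Heisenberg group has both, and none of its subsets of positive measure admits a bi-Lipschitz embedding in a Euclidean space \cite{Cheeger}.
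\end{example}

\medskip
\noindent\textbf{Earlier work.}
Cheeger and Naber \cite{CN13} used the monotonicity of the volume ratio to bound the number of scales at which a noncollapsed ball is far from a metric cone. Hyde, Villa and Violo \cite{HVV} proved that Ahlfors regular $\mathrm{RCD}$ spaces are uniformly rectifiable and satisfy the bilateral weak geometric lemma, with constants that depend on the Ahlfors regularity. Without any such hypothesis, rectifiability is due to Cheeger and Colding \cite{CC00} for limit spaces and to Mondino and Naber \cite{MN} for $\mathrm{RCD}$ spaces. Those results describe one space at a time. They do not yield uniform bounds by passing to a limit, since the limit retains nothing about the scales that tend to zero along the sequence. Collapsed limits can also be very irregular: Pan and Wei \cite{PW} gave examples whose Hausdorff dimension exceeds their rectifiable dimension. Under a two-sided bound on the sectional curvature, Eriksson-Bique \cite{EB} embedded entire balls in Euclidean space with distortion independent of the collapse.

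Several ideas in the proof are borrowed. That the number of Euclidean directions can only increase under blow-up at typical points is used in \cite{CC97,CC00} and, along collapsing sequences, by Kapovitch and Wilking \cite{KW}. The control of a harmonic chart by a maximal function in Lemma~\ref{lem:chart} comes from the same works. The monotonicity in Lemma~\ref{lem:mono} is a short consequence of the semigroup interpolation of Bakry, \'Emery and Ledoux \cite{BGL}, and we claim no novelty for it. A heat kernel tensor of the same kind, lying between $0$ and $g$, appears in recent work of Ge \cite{Ge} on Gromov's volume growth conjecture. The stopping-time construction in Section~\ref{sec:embed} is modelled on the corona decompositions of \cite{DS}.

\subsection{Consequences for Ricci limit spaces}

Let $(X,p)$ be a pointed Gromov--Hausdorff limit of $n$-manifolds $(M_i,p_i)$ with $\Ric\geq-(n-1)$. After passing to a subsequence, the measures $\vol/\vol B(p_i,1)$ converge to a \textbf{renormalized limit measure} $\nu$ on $X$ \cite{CC97}. Since our estimates are uniform, they pass to the limit.

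\begin{corollary}\label{cor:limit}
With the constants of Theorems~\ref{thm:main} and~\ref{thm:embed} respectively, the following hold.
\begin{enumerate}
\item $\nu\{x\in B(p,1):N_\eps(x)\geq m\}\leq Ce^{-cm}$ for every $\eps>0$ and $m\geq0$.
\item For every $0<\eps\leq 1/2$, some compact set $E\subseteq\overline B(p,1)$ with $\nu(E)\geq1-\eps$ embeds in $\R^q$, where $q\leq C\log(1/\eps)$, with distortion at most $C\sqrt{\log(1/\eps)}$.
\end{enumerate}
\end{corollary}

The first statement is a quantitative form of the theorem of Cheeger and Colding that $\nu$-almost every point is regular, and it is uniform over all limit spaces arising from dimension $n$.

\section{Tail estimates for the number of non-Euclidean scales}\label{sec:tail}

In this section we prove Theorem~\ref{thm:main}. We attach to each point $x$ a function $t\mapsto D_t(x)$ that is non-increasing and takes values in $[0,n]$, and show that every non-Euclidean ball causes a definite drop in it.

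Suppose that $\Ric\geq-K$ with $K>0$. Let $P_t=e^{t\Delta}$ be the heat semigroup, let $p_t(x,y)$ be its kernel, and write
\[
\Var_{x,t}f=P_t(f^2)(x)-(P_tf(x))^2,\qquad a(t)=\int_0^t2e^{-2Ks}\,ds .
\]
Let $\mathcal F$ be the linear span of the functions $P_s\varphi$ with $s\geq0$ and $\varphi\in C_c^\infty(M)$. Its members are smooth and bounded, with bounded gradient. For $f\in\mathcal F$ define
\[
\mathcal R_{x,t}(f)=\frac{a(t)\,|\nabla P_tf(x)|^2}{\Var_{x,t}f},
\]
with the convention that $\mathcal R_{x,t}(f)=0$ if $\nabla P_tf(x)=0$. We then set
\[
\lambda_k(x,t)=\sup_{\substack{V\subseteq\mathcal F\\ \dim V=k}}\ \inf_{f\in V\setminus\{0\}}\mathcal R_{x,t}(f),\qquad D_t(x)=\sum_{k=1}^n\lambda_k(x,t).
\]
We call $\lambda_1\geq\dots\geq\lambda_n$ the \textbf{Fisher spectrum}. (These are the eigenvalues of $a(t)$ times the Fisher information matrix of the family $x\mapsto p_t(x,\cdot)$, but we only use the definition above.) Each $\lambda_k$ is lower semicontinuous in $x$, and is unchanged when $(g,K,t)$ is replaced by $(r^{-2}g,r^2K,r^{-2}t)$. One should think of $D_t(x)$ as the dimension of $M$ near $x$ at scale $\sqrt t$.

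\begin{lemma}\label{lem:mono}
For every $x\in M$ and $1\leq k\leq n$, the function $t\mapsto\lambda_k(x,t)$ is non-increasing and takes values in $[0,1]$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:mono}]
Fix $T>0$ and $f\in\mathcal F$, and let
\begin{equation}\label{eq:G}
G(s)=e^{2Ks}P_s\bigl(|\nabla P_{T-s}f|^2\bigr)(x),\qquad 0\leq s\leq T.
\end{equation}
We use two standard identities of semigroup interpolation \cite{BGL}. The first is
\begin{equation}\label{eq:var}
\Var_{x,t}(P_{T-t}f)=\int_0^t2e^{-2Ks}G(s)\,ds,\qquad 0<t\leq T,
\end{equation}
and the second, which follows from Bochner's formula, is
\begin{equation}\label{eq:bochner}
G(t)-G(t')\geq2\int_{t'}^te^{2Ks}P_s\bigl(|\nabla^2P_{T-s}f|^2\bigr)(x)\,ds,\qquad 0\leq t'\leq t\leq T.
\end{equation}
(No compactness is needed for \eqref{eq:bochner}: It\^o's formula gives a local submartingale that is bounded above, and hence is a submartingale.) In particular $G$ is non-decreasing. By \eqref{eq:var}, the quantity $\Var_{x,t}(P_{T-t}f)/a(t)$ is a weighted mean of $G$ over $[0,t]$. It is therefore non-decreasing in $t$ and at least $G(0)=|\nabla P_Tf(x)|^2$. Since $P_t(P_{T-t}f)=P_Tf$, this gives
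\[
\mathcal R_{x,T}(f)\leq\mathcal R_{x,t}(P_{T-t}f)\leq1 .
\]
If $\mathcal R_{x,T}$ is positive on $V\setminus\{0\}$, then $P_{T-t}$ is injective on $V$, so $P_{T-t}V$ is a competitor for $\lambda_k(x,t)$. The lemma follows.
\end{proof}

Bounding $G(s)$ by $G(T)$ in \eqref{eq:var} gives the local Poincar\'e inequality
\begin{equation}\label{eq:poincare}
\Var_{x,T}f\leq a(T)e^{2KT}P_T(|\nabla f|^2)(x),
\end{equation}
which extends by approximation to all bounded, locally Lipschitz $f$. Theorem~\ref{thm:main} will be deduced from Lemma~\ref{lem:mono} and the following proposition.

\begin{prop}\label{prop:drop}
For each $n\geq 2$ and $\eps>0$ there exists $\delta\in(0,1)$ such that the following holds. If $Kr^2\leq\delta$ and $B(x,r)$ is not $\eps$-Euclidean, then
\[
\int_{B(x,2r)}\bigl(D_{\delta r^2}-D_{4r^2}\bigr)\,d\!\vol\geq\delta\vol B(x,r).
\]
\end{prop}

The proof uses the almost splitting theory of Cheeger and Colding, which we now recall. By a \textbf{sequence with limit $(X,x)$} we mean a sequence of pointed $n$-manifolds $(M_i,x_i)$ with $\Ric\geq-K_i$ and $0<K_i\to0$ that converges to $(X,x)$ in the pointed Gromov--Hausdorff sense. We say that $X$ \textbf{splits $\R^k$} if it is isometric to $\R^k\times Z$ for some metric space $Z$; this forces $k\leq n$. For a smooth map $u$ into $\R^k$, let $\Gram(u)$ be the matrix $(\langle\nabla u^a,\nabla u^b\rangle)_{a,b}$ and let
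\[
e(u)=|\nabla^2u|^2+|\Gram(u)-I|.
\]

\begin{theorem}[Cheeger--Colding \cite{CC96,CC97}; see also \cite{BPS}]\label{thm:CC}
Let $(M_i,x_i)$ be a sequence with limit $(X,x)$.
\begin{enumerate}
\item[(i)] If $X$ splits $\R^k$, then for each $R$ and all large $i$ there are harmonic maps $h_i:B(x_i,R)\to\R^k$ with $h_i(x_i)=0$, $|\nabla h_i|\leq C(n)$ and $\fint_{B(x_i,R)}e(h_i)\to0$.
\item[(ii)] Let $u_i:B(x_i,R_i)\to\R^k$ be smooth, where $R_i\to\infty$ and $u_i(x_i)=0$. Suppose that, for each fixed $R$, the gradients $\nabla u_i$ are uniformly bounded on $B(x_i,R)$ and $\fint_{B(x_i,R)}e(u_i)\to0$. Then $X=\R^k\times Z$, and a subsequence of $(u_i)$ converges locally uniformly to the projection onto $\R^k$.
\item[(iii)] If $X=\R^k\times Z$ and $Z$ is not a point, then there is a point $z\in B(x,1)$ at which some tangent cone splits $\R^{k+1}$.
\end{enumerate}
\end{theorem}

Part (ii) is often stated only for harmonic maps. The version above is no stronger: its hypotheses give $\Delta u_i\to0$ in mean square, so the limit is a harmonic map with orthonormal gradients \cite{AH}, and such a map is the projection of a splitting \cite{ABS}. Part (iii) is the splitting theorem applied to a tangent cone at an interior point of a short geodesic in the factor $Z$.

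We also use three other standard tools. The first is the Bishop--Gromov inequality. The second is the existence, when $KL^2\leq1$, of a smooth cutoff $\varphi:M\to[0,1]$ that equals $1$ on $B(x,L)$, is supported in $B(x,2L)$, and satisfies $L|\nabla\varphi|+L^2|\Delta\varphi|\leq C(n)$ \cite{CC96}. The third consists of the estimates of Li and Yau \cite{LY}: when $K\leq1$ and $1/2\leq s\leq1$, we have
\begin{equation}\label{eq:gauss}
C^{-1}e^{-Cd(x,y)^2}\leq p_s(x,y)\vol B(x,1)\leq Ce^{-d(x,y)^2/C}
\end{equation}
with $C=C(n)$, and
\begin{equation}\label{eq:harnack}
P_1\psi(y)\leq C(n,R)\,P_{1+s}\psi(x)\qquad\text{whenever }\psi\geq0\text{ and }d(x,y)\leq R.
\end{equation}

The next two lemmas show that splitting $\R^k$ is essentially the same as having $\lambda_k$ close to $1$. Along a sequence, the Fisher spectrum of $M_i$ is always defined using the constant $K_i$.

\begin{lemma}\label{lem:split_to_fisher}
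Let $(M_i,x_i)$ be a sequence whose limit splits $\R^k$, where $k\geq 1$. Then for each $\eta>0$,
\[
\frac{\vol\{y\in B(x_i,1):\lambda_k(y,1)\leq1-\eta\}}{\vol B(x_i,1)}\longrightarrow0.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:split_to_fisher}]
Fix $L\geq4$. Let $h_i$ be given by Theorem~\ref{thm:CC}(i) on $B(x_i,3L)$, let $\varphi_i$ be the cutoff at radius $L$, and put $f_i=\varphi_ih_i$. Then $f_i$ is smooth and compactly supported, with $|\nabla f_i|\leq C$ and $|\Delta f_i|\leq C/L$. Here and below $C=C(n)$, and $o(1)$ refers to the limit $i\to\infty$ with $L$ fixed.

The map $w_i=P_1f_i-f_i=\int_0^1P_s\Delta f_i\,ds$ satisfies $|w_i|+|\Delta w_i|\leq C/L$. Caccioppoli's inequality gives $\fint_{B(x_i,1)}|\nabla w_i|^2\leq C/L^2$, and hence
\begin{equation}\label{eq:numerator}
\fint_{B(x_i,1)}|\Gram(P_1f_i)-I|\leq C/L+o(1).
\end{equation}
The function $|\Gram(f_i)-I|$ is bounded by $C$, and its mean over $B(x_i,L)$ tends to zero. The upper bound in \eqref{eq:gauss} therefore gives
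\begin{equation}\label{eq:denominator}
\sup_{y\in B(x_i,1)}P_1\bigl(|\Gram(f_i)-I|\bigr)(y)\leq C/L+o(1).
\end{equation}
By \eqref{eq:poincare}, every unit vector $v\in\R^k$ satisfies
\[
\mathcal R_{y,1}(v\cdot f_i)\geq e^{-2K_i}\,\frac{|\nabla P_1(v\cdot f_i)(y)|^2}{P_1(|\nabla(v\cdot f_i)|^2)(y)}.
\]
Test $\lambda_k(y,1)$ on the span of the components of $f_i$. If $L$ is large in terms of $\eta$, then \eqref{eq:numerator}, \eqref{eq:denominator} and Markov's inequality show that the proportion in the statement is at most $C/(\eta L)+o(1)$. Now let $L\to\infty$.
\end{proof}

\begin{lemma}\label{lem:fisher_to_split}
Let $(M_i,x_i)$ be a sequence with limit $(X,x)$. If $\lambda_k(x_i,4)\to1$, then $X$ splits $\R^k$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:fisher_to_split}]
Choose $k$-dimensional spaces $V_i\subseteq\mathcal F$ such that $\mathcal R_{x_i,4}\geq1-\eta_i$ on $V_i\setminus\{0\}$, where $\eta_i\to0$. Let $f_i:M_i\to\R^k$ list a basis of $V_i$ with $\Var_{x_i,4}(v\cdot f_i)=a(4)$ for every unit vector $v$. Let $G_v$ be the function \eqref{eq:G} for $v\cdot f_i$, with $x=x_i$ and $T=4$. It is non-decreasing and satisfies $G_v(0)\geq1-\eta_i$, and by \eqref{eq:var} its mean over $[0,4]$ with weight $2e^{-2K_is}$ is $1$. The weights of $[0,2]$ and $[2,4]$ are in the ratio $e^{4K_i}$, so
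\begin{equation}\label{eq:Gflat}
|G_v(s)-1|\leq\eta_ie^{4K_i}\qquad\text{for all }0\leq s\leq2.
\end{equation}
Apply \eqref{eq:bochner} on $[0,2]$ to each component of $f_i$. We obtain times $s_i\in[1/2,1]$ such that the maps $u_i=P_{4-s_i}f_i-P_{4-s_i}f_i(x_i)$ satisfy
\[
\int|\nabla^2u_i|^2\,d\mu_i\to0,\qquad\text{where }\mu_i=p_{s_i}(x_i,\cdot)\vol.
\]
For each unit vector $v$, \eqref{eq:Gflat} gives $\int|\nabla(v\cdot u_i)|^2d\mu_i\to1$. The inequality \eqref{eq:poincare}, applied to $|\nabla(v\cdot u_i)|$, shows that the variance of this function under $\mu_i$ tends to zero. Thus $|\nabla(v\cdot u_i)|^2-1\to0$ in $L^1(\mu_i)$, and by polarization $\int e(u_i)\,d\mu_i\to0$. The lower bound in \eqref{eq:gauss} then gives $\fint_{B(x_i,R)}e(u_i)\to0$ for every $R$.

It remains to bound the gradients. Let $\psi=|\nabla P_{3-s_i}(v\cdot f_i)|^2$. For $y\in B(x_i,R)$, the monotonicity of \eqref{eq:G} at the point $y$, followed by \eqref{eq:harnack}, gives
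\[
|\nabla(v\cdot u_i)(y)|^2\leq e^{2K_i}P_1\psi(y)\leq C(n,R)P_{1+s_i}\psi(x_i)\leq C(n,R)\,G_v(1+s_i),
\]
which is bounded by \eqref{eq:Gflat}. The claim follows from Theorem~\ref{thm:CC}(ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:drop}]
Suppose that the proposition is false for some $\eps$. After rescaling and passing to a subsequence, we obtain numbers $\delta_i\to0$ and a sequence $(M_i,x_i)$ with limit $(X,x)$ such that no ball $B(x_i,1)$ is $\eps$-Euclidean and
\begin{equation}\label{eq:nodrop}
\int_{B(x_i,2)}(D_{\delta_i}-D_4)\,d\!\vol<\delta_i\vol B(x_i,1).
\end{equation}
Write $X=\R^k\times Z$ with $k$ as large as possible. The space $Z$ is not a point, since otherwise $B(x_i,1)$ would eventually be $\eps$-Euclidean. By Theorem~\ref{thm:CC}(iii) there are a point $z\in B(x,1)$ and scales $\rho_l\to0$ along which the blow-ups of $X$ at $z$ converge to a space $Y$ that splits $\R^{k+1}$. In particular $k+1\leq n$.

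Choose points $z_i\in M_i$ converging to $z$. Then choose $i=i(l)\to\infty$ so quickly that $\delta_i\leq\rho_l^{n+2}$ and the rescaled manifolds $(M_i,\rho_l^{-2}g_i,z_i)$ converge to $Y$. By Lemma~\ref{lem:split_to_fisher} and scale invariance, there are numbers $\eta_l\to0$ such that $\lambda_{k+1}(\cdot,\rho_l^2)\geq1-\eta_l$ on at least half of $B(z_i,\rho_l)$. By \eqref{eq:nodrop} and Bishop--Gromov,
\[
\fint_{B(z_i,\rho_l)}(D_{\delta_i}-D_4)\leq C(n)\,\delta_i\rho_l^{-n}\longrightarrow0 .
\]
Since $\delta_i\leq\rho_l^2$, Lemma~\ref{lem:mono} gives the pointwise inequalities
\[
0\leq\lambda_{k+1}(\cdot,\rho_l^2)-\lambda_{k+1}(\cdot,4)\leq D_{\delta_i}-D_4 .
\]
We can therefore find points $y_l\in B(z_i,\rho_l)$ with $\lambda_{k+1}(y_l,4)\to1$. The manifolds $(M_{i(l)},y_l)$, at their original scale, converge to $(X,z)$. Lemma~\ref{lem:fisher_to_split} now shows that $X$ splits $\R^{k+1}$, contradicting the choice of $k$.
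\end{proof}

To turn the proposition into a tail estimate we use the following standard lemma of John--Nirenberg type.

\begin{lemma}\label{lem:JN}
Suppose that $\Ric\geq-(n-1)$, and let $(B_\alpha)$ be a countable family of balls with centres in $B(p,2)$ and radii at most $2$. Suppose that there are $\kappa>0$ and Borel functions $h_\alpha\geq0$, vanishing outside $B_\alpha$, such that $\sum_\alpha h_\alpha\leq1$ and $\int h_\alpha\geq\kappa\vol B_\alpha$. Then $N=\sum_\alpha\one_{B_\alpha}$ satisfies
\[
\vol\{N\geq m\}\leq Ce^{-c\kappa m}\vol B(p,1)\qquad\text{for all }m\geq1,
\]
where $c$ and $C$ are positive constants depending only on $n$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:JN}]
Let $\Omega=B(p,4)$ and let $\mathcal M\psi(y)=\sup\{\fint_{B_\alpha}|\psi|:y\in B_\alpha\}$. By Bishop--Gromov and the Vitali covering lemma, $\mathcal M$ is of weak type $(1,1)$ with constant $C(n)$. If $q\geq2$ and $q'$ is the conjugate exponent, then by interpolation $\mathcal M$ has norm at most $C_1(n)q$ on $L^{q'}$. For $\psi\geq0$ we have
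\[
\int N\psi\leq\sum_\alpha\vol(B_\alpha)\inf_{B_\alpha}\mathcal M\psi\leq\frac1\kappa\sum_\alpha\int h_\alpha\,\mathcal M\psi\leq\frac1\kappa\int_\Omega\mathcal M\psi\leq\frac{C_1q}{\kappa}\vol(\Omega)^{1/q}\|\psi\|_{q'}.
\]
Hence $\|N\|_q\leq C_1q\kappa^{-1}\vol(\Omega)^{1/q}$. If $q:=\kappa m/(eC_1)$ is at least $2$, Markov's inequality gives $\vol\{N\geq m\}\leq e^{-q}\vol\Omega$. Otherwise we use the trivial bound $\vol\Omega$. Since $\vol\Omega\leq C(n)\vol B(p,1)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $K=n-1$, let $\delta$ be given by Proposition~\ref{prop:drop}, and write $r_j=2^{-j}$. All but $C(n,\eps)$ values of $j\geq 0$ satisfy $Kr_j^2\leq\delta$. For each such $j$, let $Z_j$ be a maximal $r_j$-separated subset of the set of $x\in B(p,1)$ for which $B(x,r_j)$ is not $\eps$-Euclidean. The balls $B(z,2r_j)$ with $z\in Z_j$ cover this set with multiplicity at most $C(n)$. Thus, on $B(p,1)$,
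\[
N_\eps\leq C(n,\eps)+\sum_j\sum_{z\in Z_j}\one_{B(z,2r_j)}.
\]
Let $h_{j,z}=\one_{B(z,2r_j)}\,(D_{\delta r_j^2}-D_{4r_j^2})$. By Proposition~\ref{prop:drop} and Bishop--Gromov, $\int h_{j,z}\geq c(n)\delta\vol B(z,2r_j)$. Each time $t$ belongs to at most $1+\log_4(4/\delta)$ of the intervals $[\delta r_j^2,4r_j^2]$, so Lemma~\ref{lem:mono} gives
\[
\sum_{j,z}h_{j,z}\leq C(n)\cdot n\bigl(1+\log_4(4/\delta)\bigr)
\]
at every point. Divide the functions $h_{j,z}$ by this constant and apply Lemma~\ref{lem:JN}.
\end{proof}

\section{Construction of the embedding}\label{sec:embed}

We now prove Theorem~\ref{thm:embed}. A non-Euclidean scale will be handled by a bounded number of distance functions, while a single harmonic chart will handle many Euclidean scales at once. The following lemma supplies these charts.

\begin{lemma}\label{lem:chart}
There exists $\eta=\eta(n)\in(0,1/10]$ such that the following holds. Suppose that $\Ric\geq-\eta r^{-2}$ and that $B(z,r/\eta)$ is $(k,\eta^2)$-Euclidean. Then there exist a $C(n)$-Lipschitz map $h:B(z,10r)\to\R^k$ with $h(z)=0$ and a Borel set $G\subseteq B(z,r/3)$ with $\vol G\geq\frac12\vol B(z,r/3)$ that have the following property. If $0<s\leq r$, the point $z'$ lies within distance $2s$ of a point of $G$, and $B(z',s/\eta)$ is $(k,\eta^2)$-Euclidean, then
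\[
|h(x)-h(x')|\geq\tfrac12d(x,x')\qquad\text{for all }x,x'\in B(z',3s)\text{ with }d(x,x')\geq s/16.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:chart}]
Suppose that there are counterexamples $(M_i,z_i)$ with $\eta=\eta_i\to0$. We may assume that $r=1$ and that $k$ is constant, so that the sequence has limit $\R^k$. By Theorem~\ref{thm:CC}(i) and a diagonal argument, there are $R_i\to\infty$ with $\eta_iR_i^2\leq1$, numbers $\delta_i\to0$, and harmonic maps $h_i:B(z_i,R_i)\to\R^k$ such that $h_i(z_i)=0$, $|\nabla h_i|\leq C(n)$ and
\[
\int_{B(z_i,R_i)}e(h_i)\leq\delta_i^2\vol B(z_i,1/3).
\]
Let $G_i$ be the set of $y\in B(z_i,1/3)$ such that $\fint_{B(y,\sigma)}e(h_i)\leq\delta_i$ for all $0<\sigma\leq R_i/2$. By the weak type $(1,1)$ maximal inequality, $G_i$ omits at most a proportion $C(n)\delta_i$ of $B(z_i,1/3)$.

For large $i$, the pair $(h_i,G_i)$ must therefore violate the last property in the lemma. Let $s_i$, $z_i'$, $x_i$, $x_i'$ witness this, and let $y_i\in G_i$ be within distance $2s_i$ of $z_i'$. The manifolds $(M_i,s_i^{-2}g_i,y_i)$ form a sequence with limit $\R^k$. Since $s_i\leq1$ and $y_i\in G_i$, the maps $u_i=(h_i-h_i(y_i))/s_i$ satisfy the hypotheses of Theorem~\ref{thm:CC}(ii) in the rescaled metrics. A subsequence thus converges locally uniformly to the projection of a splitting $\R^k=\R^k\times Z$. Here $Z$ must be a point, so the limit is an isometry. In the rescaled metrics, $x_i$ and $x_i'$ lie within distance $5$ of $y_i$ and are at least $1/16$ apart. Hence $|h_i(x_i)-h_i(x_i')|/d(x_i,x_i')\to1$ along the subsequence, which is a contradiction.
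\end{proof}

Fix $\eta$ as in the lemma. Take $K=n-1$, and let $\delta$ be given by Proposition~\ref{prop:drop} with $\eta^2$ in place of $\eps$. Write $\ell_j=16^{-j}$, and choose $j_0=j_0(n)$ so that $\ell_{j_0}\leq\eta/10$ and $K(\ell_{j_0}/\eta)^2\leq\min\{\delta,\eta\}$. All constants in the rest of this section depend only on $n$.

We use the dyadic cubes of Christ, in the form given by Hyt\"onen and Kairema \cite{HK}, in the doubling metric space $\overline B(p,3)$. These are nested finite Borel partitions $\mathcal D_j$, $j\geq j_0$, such that each $Q\in\mathcal D_j$ has a centre $z_Q$ with
\[
B(z_Q,\ell_Q/3)\subseteq Q\subseteq B(z_Q,2\ell_Q),\qquad\text{where }\ell_Q:=\ell_j.
\]
We keep only the cubes that meet $\overline B(p,1)$, for which these inclusions hold with balls of $M$. Cubes of different generations are regarded as distinct even if they coincide as sets.

Call $Q$ \textbf{flat} if $B(z_Q,\ell_Q/\eta)$ is $(k,\eta^2)$-Euclidean for some $k$. For a flat cube, fix such a value $k(Q)$, and let $h_Q$ and $G_Q\subseteq Q$ be given by Lemma~\ref{lem:chart} with $z=z_Q$ and $r=\ell_Q$. Let $\mathcal N$ be the family of cubes that are not flat. We define a family $\mathcal C$ of flat cubes by induction on the generation: a flat cube $Q$ is placed in $\mathcal C$ unless it has a strict ancestor $P\in\mathcal C$ with $k(P)=k(Q)$ and $G_P\cap Q\neq\emptyset$. This rule has two consequences.
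\begin{enumerate}
\item[(a)] Every flat cube $Q$ meets $G_P$ for some $P\in\mathcal C$ with $k(P)=k(Q)$ that is either $Q$ or an ancestor of $Q$.
\item[(b)] For each $k$, the sets $G_P$ with $P\in\mathcal C$ and $k(P)=k$ are pairwise disjoint.
\end{enumerate}
Let $B_Q=B(z_Q,2\ell_Q/\eta)$, and define $N=\sum_{Q\in\mathcal N\cup\mathcal C}\one_{B_Q}$.

\begin{lemma}\label{lem:count}
We have $\vol\{N\geq m\}\leq Ce^{-cm}\vol B(p,1)$ for every $m\geq1$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
To $Q\in\mathcal C$ we assign the function $\one_{G_Q}$. By (b), these functions sum to at most $n+1$. To $Q\in\mathcal N$ we assign the function $\one_{B_Q}(D_{\delta r^2}-D_{4r^2})$, where $r=\ell_Q/\eta$. The balls $B_Q$ of any one generation have bounded overlap, so Lemma~\ref{lem:mono} shows, as in the proof of Theorem~\ref{thm:main}, that these functions also have a bounded sum. In both cases the function assigned to $Q$ has integral at least $c\vol B_Q$, by Bishop--Gromov together with Lemma~\ref{lem:chart} or Proposition~\ref{prop:drop} respectively. The claim follows from Lemma~\ref{lem:JN}.
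\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
By Lemma~\ref{lem:count} there is a positive integer $m\leq C\log(1/\eps)$ such that
\[
E=\{x\in\overline B(p,1):N(x)\leq m\}
\]
has volume at least $(1-\eps)\vol B(p,1)$. This set is compact, since $N$ is lower semicontinuous. Let $\mathcal S$ be the family of cubes in $\mathcal N\cup\mathcal C$ that meet $E$, and write $Q^*=B(z_Q,5\ell_Q)$.

We first colour $\mathcal S$ with $m$ colours so that distinct cubes $P,Q$ of the same colour have $P^*\cap Q^*=\emptyset$. List $\mathcal S$ in order of generation and colour greedily. Given $Q\in\mathcal S$, pick $x\in Q\cap E$. If $P$ precedes $Q$ and $P^*$ meets $Q^*$, then $d(x,z_P)\leq12\ell_P$, so $x\in B_P$. Since also $x\in B_Q$ and $N(x)\leq m$, there are at most $m-1$ such cubes $P$, and a colour is available for $Q$.

Next we attach a map $\psi_Q:M\to\R^{q_0}$ to each $Q\in\mathcal S$, where $q_0=q_0(n)$ is large enough and unused coordinates are set to zero. Let $\varphi_Q=\min\{1,(4-d(\cdot,z_Q)/\ell_Q)_+\}$. If $Q\in\mathcal C$, put $\psi_Q=\varphi_Qh_Q$. If $Q\in\mathcal N$, let $W_Q$ be a maximal $(\ell_Q/64)$-separated subset of $B(z_Q,3\ell_Q)$, which has at most $C$ points, and put $\psi_Q=\varphi_Q\cdot(d(\cdot,w))_{w\in W_Q}$. In both cases $\psi_Q$ is $C$-Lipschitz and vanishes outside $Q^*$.

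For $1\leq b\leq m$, let $F_b$ be the sum of the maps $\psi_Q$ over the cubes of colour $b$. The sets $Q^*$ involved are disjoint, so $F_b=\psi_Q$ on $Q^*$ and $F_b$ is $2C$-Lipschitz. Finally, let $F_0$ list the distances to the points of a maximal $(\ell_{j_0}/4)$-separated subset of $\overline B(p,1)$, and define
\[
F=2\,(F_0,F_1,\dots,F_m).
\]
This map takes values in a Euclidean space of dimension at most $Cm$, and it is $C\sqrt m$-Lipschitz. It remains to show that for distinct $x,x'\in E$ there is some $0\leq b\leq m$ with $|F_b(x)-F_b(x')|\geq d(x,x')/2$.

If $d(x,x')>\ell_{j_0}$, then $F_0$ has this property: consider the distance to a net point within $\ell_{j_0}/4$ of $x$. Otherwise, let $Q$ be the cube containing $x$ with $\ell_Q/16<d(x,x')\leq\ell_Q$, so that $x,x'\in B(z_Q,3\ell_Q)$.

Suppose first that $Q$ is not flat. Then $Q\in\mathcal S$, and $\varphi_Q=1$ at both points. Choosing $w\in W_Q$ within $\ell_Q/64$ of $x$, we find that
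\[
|\psi_Q(x)-\psi_Q(x')|\geq d(x',w)-d(x,w)\geq d(x,x')-\ell_Q/32\geq\tfrac12d(x,x'),
\]
so we may take $b$ to be the colour of $Q$.

Suppose now that $Q$ is flat, and let $P$ be given by (a). Since $x\in P$, we have $P\in\mathcal S$ and $x,x'\in B(z_P,3\ell_P)$, where $\psi_P=h_P$. The centre $z_Q$ lies within distance $2\ell_Q$ of a point of $G_P$, and $k(Q)=k(P)$. Lemma~\ref{lem:chart}, applied with $z'=z_Q$ and $s=\ell_Q$, gives $|h_P(x)-h_P(x')|\geq d(x,x')/2$. We take $b$ to be the colour of $P$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:limit}]
In length spaces, closed balls of a fixed radius vary continuously under pointed Gromov--Hausdorff convergence. Thus $U=\{x\in B(p,1):N_\eps(x)\geq m\}$ is open. Moreover, if $x_i\in M_i$ converge to a point of $U$, then $x_i\in B(p_i,1)$ and $N_\eps(x_i)\geq m$ for all large $i$. The first claim follows from Theorem~\ref{thm:main} and the weak convergence of the measures.

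For the second, let $E_i$ and $F_i$ be given by Theorem~\ref{thm:embed}, normalized so that $F_i(p_i)=0$. Along a subsequence the target dimension is constant, the sets $E_i$ converge to a compact set $E$, and the maps $F_i$ converge locally uniformly to a map $F$. The two-sided bounds on $F_i$ pass to the limit, and $\nu(E)\geq1-\eps$ by weak convergence.
\end{proof}

\end{document}
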